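\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\TT{\mathbb{T}}
\newcommand\OO{\mathcal{O}}
\newcommand\cE{\mathcal{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\hL{\widehat{\Lambda}}
\DeclareMathOperator\NS{NS}
\DeclareMathOperator\MT{MT}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\adj{adj}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\codim{codim}

\begin{document}

\begin{center}
\Large Unirational quartic fourfolds are dense in moduli
\end{center}
\begin{center}
Claude\\
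Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent{\bf Abstract}:
We will prove that every smooth complex quartic hypersurface in $\PP^5$ can be
made unirational by an arbitrarily small change of its coefficients. Each such
fourfold has a quartic surface with a triple point as a linear section. The lines
with triple contact at the points of this surface form a quadric surface bundle,
and we will show by Hodge theory that this bundle acquires a rational section on
a dense set of parameters. The approximating fourfolds can be chosen to be
defined over a number field, or to have no primitive Hodge classes.
\medskip

\noindent{\bf Keywords}: unirationality, quartic fourfolds, quadric surface
bundles, N\'eron--Severi group, Noether--Lefschetz loci, Ax--Schanuel theorem.

\begin{center}
\begin{tabular}{rl}
1.& Introduction\\
2.& Quadric surface bundles and Hodge loci\\
3.& Proof of the main theorem\\
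4.& The rank of the period map\\
5.& The monodromy group is large\\
6.& Examples without primitive Hodge classes\\
  & References
\end{tabular}
\end{center}

\section{Introduction}

In 1952, U.~Morin \cite{Mo} completed the proof that a general complex quartic
hypersurface in $\PP^n$ is unirational for $n\geq 6$; a modern account is in
\cite{CM}. For $n=4$ and $n=5$ the question is still open, and only special
examples are known. B.~Segre \cite{Se} found smooth unirational quartic
threefolds. Building on his method, M.~Marchisio \cite{Mar} obtained a family of
smooth unirational quartic fourfolds of dimension $114$, inside the $\PP^{125}$
of all quartics. A general quartic fourfold containing a plane is also
unirational, see \cite{Mas}, and this gives a locus of codimension $6$.

As far as we know, all smooth unirational quartic fourfolds found so far lie in a
proper Zariski closed subset of $\PP^{125}$. A very general quartic fourfold is
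not stably rational \cite{To}, and J.~Koll\'ar has conjectured that most
rationally connected varieties are not even unirational, see \cite{Ko2},
Conj.~4.1.6. This raises the question whether the unirational quartic fourfolds
are confined to a proper closed subset. Our main theorem says that they are not,
even for the Euclidean topology.

\begin{theorem}\label{main}
The unirational quartic fourfolds are dense, for the Euclidean topology, in the
space of all smooth quartic hypersurfaces in $\PP^5_\C$. In particular they are
Zariski dense.
\end{theorem}

The theorem does not decide whether a general quartic fourfold is unirational. A
more precise form is Theorem \ref{precise}, and Corollary \ref{numberfield} gives
a dense set of examples over number fields.

Section 2 contains the general tools. The first is Segre's construction, which
makes a quartic fourfold unirational as soon as a certain quadratic form of rank
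$4$ is isotropic along a rational surface in it. In one dimension more the form
has rank $5$, and isotropy follows from the Tsen--Lang theorem. In rank $4$ there
is an obstruction in the Brauer group of a double cover $S$ of the surface. It
vanishes when the N\'eron--Severi group of $S$ acquires a class of the right
parity. The use of dense Noether--Lefschetz loci to produce sections of quadric
surface bundles is due to Hassett, Pirutka and Tschinkel \cite{HPT}, following
ideas of Green and Voisin; see also \cite{Pa} and \cite{Ben}. In place of Green's
infinitesimal criterion we will use the Ax--Schanuel theorem of Bakker and
Tsimerman \cite{BT}, in the way of Khelifa and Urbanik \cite{KU} and of
Eterovi\'c and Scanlon \cite{ES}; see also \cite{BKU}.

In Section 3 we will apply these tools to a linear section with a triple point.
The resulting surfaces $S$ have geometric genus $70$, so a new divisor class
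imposes $70$ conditions. The proof of Theorem \ref{main} then rests on two facts.
The periods of $S$ depend on at least $70$ parameters, as we will see in
Section 4, and the monodromy group is as large as possible, as we will see in
Section 5.

One may wonder whether our fourfolds, like those containing a plane, owe their
unirationality to an extra algebraic class. In Section 6 we will show that a
dense set of them has no such class.

\section{Quadric surface bundles and Hodge loci}

We work over $\C$. Unless stated otherwise, ``dense'' refers to the Euclidean
topology. Set $V=\C^6$. For a quartic form $F$ on $V$, let $M(x)$ be the Hessian
matrix of $F$ at $x$, viewed as a symmetric bilinear form on $V$. Euler's formula
gives
$$
M(x)(x,v)=3\,dF_x(v),\qquad M(x)(x,x)=12\,F(x).
$$
So if $x$ is a smooth point of $X=\{F=0\}$, then $x$ is isotropic for $M(x)$ and
is not in its kernel. Hence $M(x)$ induces a quadratic form $q_x$ on the
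$4$-dimensional space $x^\perp/\langle x\rangle$, with the same corank as $M(x)$.
The zeros of $q_x$ correspond to the lines that meet $X$ at $x$ with multiplicity
at least $3$. The following is a version of the construction in \cite{Se}.

\begin{proposition}\label{segre}
Let $X\subset\PP^5$ be a smooth quartic and let $Z_0\subset X$ be an irreducible
rational surface. Suppose that $q_z\neq0$ for all $z\in Z_0$, and that at the
generic point of $Z_0$ the form $q$ is nondegenerate and isotropic over
$\C(Z_0)$. Then $X$ is unirational.
\end{proposition}

\begin{proof}
Let $W$ be the variety of pairs $(z,\ell)$, where $z\in Z_0$ and the line $\ell$
meets $X$ at $z$ with multiplicity at least $3$. All fibers of $W\to Z_0$ are
quadric surfaces. The generic fiber is smooth and has a rational point, so its
closure $W_0$ is a rational fourfold. Any other component of $W$ has dimension at
most $3$. On the open subset of $W$ where $\ell\not\subset X$, the equality
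$\ell\cdot X=3z+\rho(z,\ell)$ defines a morphism $\rho$ to $X$. It suffices to
show that a general point $x\in X$ is in the image of $\rho$, for then $W_0$
dominates $X$.

Every line of $X$ through a general point is free, see \cite{Ko1}, II.3.11. The
normal bundle of a line has rank $3$ and degree $0$, so the scheme of lines has
dimension $3$ at a free line. A general deformation of a free line misses $Z_0$,
see \cite{Ko1}, II.3.7. Thus the free lines meeting $Z_0$ sweep out a set of
dimension at most $3$. We may therefore assume that $x\notin Z_0$ and that no
line of $X$ through $x$ meets $Z_0$.

The two equations $dF_z(x)=0$ and $M(z)(x,x)=0$ have a common solution $z$ on the
projective surface $Z_0$. If $\ell$ is the line through $z$ and $x$, then
$(z,\ell)\in W$ and $\ell\not\subset X$, so $\rho(z,\ell)=x$.
\end{proof}

\begin{definition}
Let $Y$ be a smooth variety. A quadratic form on a vector bundle of rank $4$ on
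$Y$, with values in a line bundle, has {\em simple degeneration} if the zero
scheme of its discriminant is a smooth nonempty divisor.
\end{definition}

Such a form has corank at most $1$ everywhere. Let $S\to Y$ be the double cover
obtained by taking a square root of the discriminant. The lines in the fibers of
the associated quadric surface bundle form an \'etale locally trivial
$\PP^1$-bundle over $S$, see \cite{HVV}, Prop.~3.3. We write
$\beta\in H^2(S,\Z/2)$ for the obstruction to lifting its structure group from
$\mathrm{PGL}_2$ to $\mathrm{SL}_2$. The formation of $S$ and $\beta$ commutes
with restriction to subvarieties on which the degeneration is still simple.

\begin{lemma}\label{brauer}
Suppose that $Y$ is projective and that $\beta$ is the reduction of a class of
type $(1,1)$ in $H^2(S,\Z)$. Then the quadratic form is isotropic over $\C(Y)$.
\end{lemma}

\begin{proof}
By the Lefschetz theorem on $(1,1)$-classes, $\beta$ comes from a line bundle.
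The Kummer sequence shows that its image in the Brauer group of $S$ is zero. This
image is the class of the $\PP^1$-bundle, which therefore has a rational section.
So the generic quadric contains a line defined over $\C(S)$. The conjugate of
this line over $\C(Y)$ belongs to the other ruling, and the two lines meet in a
point defined over $\C(Y)$.
\end{proof}

Next we state the Ax--Schanuel theorem. Consider a polarized integral variation
of Hodge structure on a smooth variety $Y$. After passing to a finite \'etale
cover, assume that the Zariski closure $\mathbf G$ of the monodromy group
$\Gamma$ is connected. Let $\cD$ be the $\mathbf G(\R)$-orbit of the Hodge
structure of a fiber, let $\check\cD$ be its compact dual, and let
$\varphi\colon Y\to\Gamma\backslash\cD$ be the period map. Set
$\mathcal W=Y\times_{\Gamma\backslash\cD}\cD\subset Y\times\check\cD$. A {\em weak
Mumford--Tate subvariety} of $Y$ is the inverse image under $\varphi$ of the image
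of an orbit $\mathbf N(\R)\,h\subset\cD$, where $\mathbf N$ is a normal
$\Q$-subgroup of the Mumford--Tate group $\MT(h)$.

\begin{theorem}\label{as}
Let $\mathcal V\subset Y\times\check\cD$ be an algebraic subvariety. If an
irreducible analytic component of $\mathcal V\cap\mathcal W$ has codimension less
than $\codim\mathcal V+\codim\mathcal W$ in $Y\times\check\cD$, then its
projection to $Y$ lies in a proper weak Mumford--Tate subvariety.
\end{theorem}

\begin{proof}
See \cite{BT}, Thm.~1.1.
\end{proof}

The next proposition follows the method of \cite{KU}, Thm.~1.9, and \cite{ES}.
We give the proof because we will need to prescribe the new Hodge class modulo
$2$.

\begin{proposition}\label{cone}
Let $U$ be a Zariski open subset of an affine space. Let $\TT$ be a polarized
integral variation of weight $2$ on $U$, with Hodge numbers $(g,m,g)$, where
$g\geq2$ and $m\geq1$. Suppose that the Zariski closure of the monodromy group
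contains the special orthogonal group, and that the differential of the period
map has rank at least $g$ everywhere. Let $\Omega\subset U$ be an open ball, and
identify the fibers of $\TT$ over $\Omega$ with a fixed lattice $T$. Then there
is a nonempty open cone in $T_\R$, each element of which is of type $(1,1)$ at
some point of $\Omega$.
\end{proposition}

\begin{proof}
Let $Y$ be the intersection of $U$ with an affine subspace of dimension $g$. By
Zariski's Lefschetz theorem, $\pi_1(Y)\to\pi_1(U)$ is surjective for a general
subspace. Among those we choose one for which the period map of $Y$ is an
immersion at some point $t\in Y\cap\Omega$. After moving $t$ slightly, we may
assume that it is Hodge generic in $Y$. The Mumford--Tate group of the Hodge
structure $h_t$ then contains $\SO(T_\Q)$, see \cite{An}, Thm.~1.

Take a nonzero $\lambda\in T_\R$ that is of type $(1,1)$ at $t$. It is not
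isotropic. The variety $\check\cD$ parametrizes the isotropic subspaces
$F^2\subset T_\C$ of dimension $g$. Those orthogonal to $\lambda$ form a
subvariety $\check\cD_\lambda$ of pure codimension $g$. We claim that $t$ is an
isolated point of
$$
\{s\in Y\cap\Omega : \lambda\perp F^2_s\}.
$$
Suppose not, and set $\mathcal V=Y\times\check\cD_\lambda$. Then
$\mathcal V\cap\mathcal W$ has a component of positive dimension through
$(t,h_t)$, whereas $\codim\mathcal V+\codim\mathcal W=\dim(Y\times\check\cD)$.
By Theorem \ref{as}, a curve germ through $t$ lies in a proper weak
Mumford--Tate subvariety. After translating by an element of $\Gamma$, this
subvariety is defined by an orbit $\mathbf N(\R)\,h$ containing $h_t$. It follows
that
$$
\SO(T_\Q)\subset\MT(h_t)\subset\MT(h)\subset\mathbb G_m\cdot\SO(T_\Q).
$$
As $\SO(T_\Q)$ is almost simple, $\mathbf N$ is either central or contains
$\SO(T_\Q)$. In the first case the orbit is a point, although the period map is
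an immersion at $t$. In the second case the orbit is open in $\cD$, although the
subvariety is proper. This proves the claim.

Choose a holomorphic frame $\omega_1,\ldots,\omega_g$ of $F^2$ near $t$. For
$\mu\in T_\R$ define a holomorphic map from a neighborhood of $t$ in $Y$ to $\C^g$
by $f_\mu(s)=(\langle\mu,\omega_i(s)\rangle)_i$. We have $\dim Y=g$, and
$f_\lambda$ has an isolated zero at $t$, which has positive local degree. Hence
$f_\mu$ has a zero $s\in Y\cap\Omega$ for every $\mu$ close to $\lambda$. Being
real and orthogonal to $F^2_s$, the class $\mu$ is of type $(1,1)$ at $s$, and so
are its multiples.
\end{proof}

\section{Proof of the main theorem}

Choose coordinates $x_0,x_1,x_2,x_3,y_1,y_2$ on $V$. Let $\hL\subset V$ be given
by $y_1=y_2=0$, let $\Lambda\cong\PP^3$ be its projectivization, and set
$p=[1:0:0:0]\in\Lambda$. Let $J$ be the vector space of quartic forms
\begin{equation}\label{form}
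F=G+y_1C_1+y_2C_2+\tfrac12\sum_{i,j=1}^2Q_{ij}\,y_iy_j,\qquad G=x_0g_3+g_4.
\end{equation}
Here $g_3$ and $g_4$ are forms of degree $3$ and $4$ in $x_1,x_2,x_3$, while the
$C_i$ and the $Q_{ij}=Q_{ji}$ are cubic and quadratic forms in $x_0,\ldots,x_3$.
Thus $\dim J=25+40+30=95$. Let $R$ be the $21$-dimensional space of quartic forms
in the ideal $(y_1,y_2)^3$. Then $J\oplus R$ consists of the quartic forms whose
restriction to $\Lambda$ vanishes to order at least $3$ at $p$.

\begin{lemma}\label{monoid}
After a linear change of coordinates, the equation of any smooth quartic
$X\subset\PP^5$ lies in $J\oplus R$.
\end{lemma}

\begin{proof}
As $X$ is smooth, $x\mapsto M(x)$ defines a morphism from $X$ to the projective
space of symmetric matrices. It is given by quadratic forms, so it is finite. Its
image has dimension $4$, and therefore meets the locus of matrices of rank at
most $4$, which has codimension $3$. Let $p\in X$ map to this locus. All maximal
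totally isotropic subspaces for $M(p)$ have dimension at least $4$, so $p$ lies
in a totally isotropic subspace $\hL$ of dimension $4$. The second derivatives of
the restriction of the equation to $\hL$ then vanish at $p$.
\end{proof}

We will deduce Theorem \ref{main} from the following statement.

\begin{theorem}\label{precise}
There is a dense subset $\Sigma\subset J$ such that for every $F\in\Sigma$, every
smooth quartic fourfold with equation in $F+R$ is unirational.
\end{theorem}

From now on $M$ denotes the restriction to $\Lambda$ of the Hessian matrix of
$F\in J$, that is,
$$
M=\begin{pmatrix}(\partial_i\partial_jG)&(\partial_iC_j)\\
(\partial_jC_i)&(Q_{ij})\end{pmatrix}.
$$
It does not change if we add an element of $R$ to $F$. Let $V'\subset V$ be the
hyperplane $y_2=0$. Let $M'$ be the restriction of $M$ to $V'$, and let $M''$ be
the $6\times5$ matrix formed by the first five columns of $M$. Set
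$$
D=\det M,\qquad D'=\det M',\qquad Z_0=\{G=0\}\subset\Lambda .
$$
The upper left $4\times4$ block of $M(p)$ is zero. So $M(p)$ has corank at least
$2$ and $M'(p)$ has corank at least $3$. Hence $D$ vanishes to order at least $2$
at $p$, and $D'$ to order at least $3$.

\begin{lemma}\label{generic}
There is a nonempty Zariski open subset $U\subset J$ on which the following hold.
\begin{itemize}
\item[\rm(a)] The plane cubic $g_3=0$ is smooth and meets $g_4=0$ transversally.
\item[\rm(b)] The six cubics $\partial_0G,\ldots,\partial_3G,C_1,C_2$ are linearly
independent and have no common zero on $Z_0$.
\item[\rm(c)] The subscheme of $\Lambda$ defined by the $5\times5$ minors of $M$
is finite, meets $Z_0$ only in $p$, and is reduced at $p$.
\item[\rm(d)] The curve $D=0$ on $Z_0\setminus\{p\}$ is smooth, and the quadratic
part of $D$ at $p$ cuts out six distinct points on the cubic $g_3=0$.
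\item[\rm(e)] On $Z_0\setminus\{p\}$ the matrix $M'$ has corank at most $1$, and
the maximal minors of $M''$ define a finite reduced scheme.
\end{itemize}
\end{lemma}

\begin{proof}
Condition (a) holds for general $F$. It implies that $p$ is the only singular
point of $Z_0$ and has multiplicity $3$, so that $Z_0$ is not a cone. Hence the
$\partial_iG$ are independent, and so are the six cubics for general $C_1,C_2$.

The conditions at $p$ in (b), (c) and (d) are open, so one example suffices. Take
$$
F=x_0(x_1^3+x_2^3+x_3^3+cx_1x_2x_3)+g_4+x_0^3y_1+x_0^2x_3y_2
$$
with $c\neq0$ small. Then $C_1(p)\neq0$, and the kernel of $M(p)$ is spanned by
the $x_1$- and $x_2$-directions. On the chart $x_0=1$, the Schur complement of the
remaining invertible $4\times4$ block is
$$
\begin{pmatrix}6x_1&cx_3\\cx_3&6x_2\end{pmatrix}+\text{terms of order at least $2$}.
$$
Its entries generate the maximal ideal of $p$, and the conic
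$36x_1x_2=c^2x_3^2$ is transversal to the cubic.

Now let $x\neq p$. Choose a basis $b_0,\ldots,b_3$ of $\hL$ in which $b_0$ and
$b_1$ represent $p$ and $x$, and use the corresponding coordinates. For every
quadratic form $\psi$ on $V$ without a term $x_0^2$ we have $x_1^2\psi\in J$. It
follows that $F\mapsto M(x)$ maps $J$ onto the space of symmetric matrices
$(m_{ij})$ with $m_{00}=0$. In this space the matrices of corank at least $2$ have
codimension $3$. This gives the finiteness in (c).

We have $x\in Z_0$ if and only if $m_{11}=0$. So the variety
$$
\mathcal I=\{(F,x):x\in Z_0\setminus\{p\}\},
$$
of dimension $\dim J+2$, admits locally over $\Lambda\setminus\{p\}$ a smooth map
to the vector space $\Pi=\{m_{00}=m_{11}=0\}$. Consider the following subsets of
$\Pi$.
\begin{itemize}
\item[(i)] The kernel of $M'$ meets $\langle b_0,b_1\rangle$ nontrivially. Then
$m_{01}=0$ and a $2\times3$ block has rank at most $1$, so the codimension is $3$.
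\item[(ii)] The kernel of $M$ or of $M'$ contains a $2$-dimensional subspace $K$
with $K\cap\langle b_0,b_1\rangle=0$. The conditions $m_{00}=m_{11}=0$ are
independent on the forms that vanish on $K$ in this way. So the codimension is
$3$, as it is in the space of all symmetric matrices.
\end{itemize}
The inverse images of these sets in $\mathcal I$ do not dominate $J$. This proves
the rest of (b) and (c), and the first part of (e).

Consider a point of $\Pi$ outside (i) and (ii) at which $M$ has a kernel vector
$k\neq0$. Then $k\notin\langle b_0,b_1\rangle$. For every nonzero $u\in V$, the
product $ku\in\mathrm{Sym}^2V$ therefore lies outside
$\langle b_0^2,b_1^2\rangle$, which means that the linear form
$\delta\mapsto\delta(k,u)$ is nonzero on $\Pi$. For $u=k$ this form is
proportional to the differential of $\det M$. If $k\in V'$, then the forms with
$u$ in the plane $\{u:M(u,V')=0\}$ span the differentials of the maximal minors
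of $M''$. So outside (i) and (ii), the determinant defines a smooth divisor in
$\Pi$, and those minors define a smooth subscheme of codimension $2$. Generic
smoothness, applied to their inverse images in $\mathcal I$, gives the rest of
(d) and (e).
\end{proof}

For $F\in U$, let $Z\to Z_0$ be the blow-up of $p$. Let $E$ be its exceptional
curve, with canonical section $e\in H^0(Z,\OO(E))$. Projection from $p$ defines a
morphism $\sigma\colon Z\to\PP^2$. By (a), it is the blow-up of the set $\Xi$ of
twelve points $g_3=g_4=0$, and $E$ is the strict transform of the cubic $g_3=0$.
In particular $Z$ is a smooth rational surface. Let $H$ be the pull-back of the
hyperplane class of $\Lambda$, so that $L=H-E$ is the pull-back of the class of a
line. We have
$$
H^2=4,\qquad H\cdot E=0,\qquad E^2=-3,\qquad K_Z=-E.
$$
Since $Z$ embeds in $\Lambda\times\PP^2$, the class $aH+bL$ is very ample for
$a,b>0$. Set
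$$
N=6H-E=5H+L,\qquad P=K_Z+N=6H-2E=4H+2L.
$$
On $Z$ we can write $D=e^2d$ with $d\in H^0(Z,2N)$. By (d), the zero scheme $B$ of
$d$ is a smooth curve that meets $E$ transversally. Let $\pi\colon S\to Z$ be the
double cover $w^2=d$. As $F$ varies, the surfaces $Z$ and $S$ form smooth
projective families over $U$.

\begin{lemma}\label{invariants}
We have $p_g(S)=70$, and $H^2(S,\Z)\to H^2(S,\Z/2)$ is surjective.
\end{lemma}

\begin{proof}
We have $K_S=\pi^*P$ and $H^0(S,K_S)=H^0(Z,P)\oplus H^0(Z,K_Z)=H^0(Z,P)$. By
Kodaira vanishing and Riemann--Roch this space has dimension
$$
1+\tfrac12P\cdot N=1+\tfrac12(144-6)=70.
$$
Let $j$ be the inclusion of $Z\setminus B$ in $Z$. The trace gives an exact
sequence $0\to\Z/2\to\pi_*\Z/2\to j_!\Z/2\to0$. We have $H^1(Z,\Z/2)=0$. As
$Z\setminus B$ is a smooth affine surface, also $H^1_c(Z\setminus B,\Z/2)=0$.
Hence $H^1(S,\Z/2)=0$. So $H^3(S,\Z)\cong H_1(S,\Z)$ has no $2$-torsion, which
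implies the surjectivity.
\end{proof}

By (b), the forms $q_x$ define a quadratic form $q$ with values in $\OO(2H)$ on
the vector bundle $\cE=\OO(-H)^\perp/\OO(-H)$ of rank $4$ on $Z$. Here $\OO(-H)$
is the tautological subbundle of $V\otimes\OO_Z$. Splitting off a hyperbolic plane
from $M$ shows that the discriminant of $q$ is $-D$. The degeneration of $q$ along
$E$ is not simple, but it can be removed.

\begin{lemma}\label{modify}
There is a quadratic form $q'$ on $Z$ with discriminant $-d$, which is similar to
$q$ over $\C(Z)$. It is defined on the whole family of surfaces $Z$ over $U$.
\end{lemma}

\begin{proof}
The subspace $\hL$ is totally isotropic for $M(p)$. So it defines a totally
isotropic subbundle of rank $3$ of $\cE|_E$. Let $\cE'\subset\cE$ be the sheaf of
sections whose restriction to $E$ lies in this subbundle. It is locally free, with
$\det\cE'=(\det\cE)(-E)$. The restriction of $q$ to $\cE'$ is divisible by $e$,
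and we set $q'=e^{-1}q|_{\cE'}$. Its discriminant is $e^{-4}\cdot e^2\cdot(-D)=-d$.
The construction involves no choices.
\end{proof}

Thus $q'$ has simple degeneration, with associated double cover $S$. We obtain
classes $\beta\in H^2(S,\Z/2)$. They are the restrictions of one class on the
total space of the family, so they are locally constant over $U$. The following
two propositions will be proved in Sections 4 and 5.

\begin{proposition}\label{rank}
At every point of $U$, the differential of the period map of $H^2(S)$ has rank at
least $70$.
\end{proposition}

\begin{proposition}\label{monodromy}
Let $F\in U$ be very general, and let $T$ be the orthogonal complement of $\NS(S)$
in $H^2(S,\Z)/\mathrm{torsion}$. Then $T$ is stable under the monodromy of the
family over $U$, and the image of the monodromy group is Zariski dense in the
orthogonal group of $T$. The lattice $T$ contains vectors of negative square.
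\end{proposition}

\begin{proof}[Proof of Theorem \ref{precise}]
Let $\Sigma$ be the set of $F\in U$ for which $q$ is isotropic over $\C(Z)$. For
$F\in\Sigma$, let $X$ be a smooth quartic with equation in $F+R$. It contains
$Z_0$, and its Hessian matrix along $Z_0$ is $M$. By (c), the form $q_z$ has rank
at least $3$ for $z\neq p$. It has rank $2$ for $z=p$, since otherwise the minors
in (c) would vanish to order $2$ there. It is generically nondegenerate by (d).
So $X$ is unirational by Proposition \ref{segre}.

It remains to show that $\Sigma$ meets every open ball $\Omega\subset U$. The
lattice $T$ of Proposition \ref{monodromy} defines a polarized variation $\TT$ on
$U$, whose orthogonal complement is everywhere of type $(1,1)$. Its Hodge numbers
are $(70,m,70)$ by Lemma \ref{invariants}. We have $m\geq1$, because $T$ contains
vectors of negative square. By Propositions \ref{rank} and \ref{monodromy} we may
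apply Proposition \ref{cone}. Let $\mathcal C\subset T_\R$ be the resulting open
cone.

Identify the groups $H^2(S,\Z)$ over $\Omega$. By Lemma \ref{invariants} we can
lift $\beta$ to an integral class $b$. Let $b_T\in T_\Q$ be its orthogonal
projection. The cone $\mathcal C$ contains arbitrarily large balls, so there is a
$\mu\in T$ with $b_T+2\mu\in\mathcal C$. Lift $\mu$ to $H^2(S,\Z)$. At some point
$F\in\Omega$ the class $b_T+2\mu$ is of type $(1,1)$, and then so is $b+2\mu$.
This class reduces to $\beta$. By Lemmas \ref{brauer} and \ref{modify} we conclude
that $F\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{monoid} we may assume that a given smooth quartic has equation
$F+F'$, with $F\in J$ and $F'\in R$. If we replace $F$ by a sufficiently close
element of $\Sigma$, then the quartic stays smooth and is unirational.
\end{proof}

\begin{corollary}\label{numberfield}
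The smooth quartic fourfolds that are defined and unirational over some number
field are dense among all smooth complex quartic fourfolds.
\end{corollary}

\begin{proof}
For $n\geq1$, consider the pairs $(F,f)$, where $F$ is a smooth quartic form and
$f$ is a sextuple of forms of degree $n$ in five variables, such that $F(f)=0$ and
the Jacobian matrix of $f$ has generic rank $5$. These pairs form a variety over
$\Q$, so those with algebraic coordinates are dense among them. Every unirational
$F$ occurs in such a pair for some $n$.
\end{proof}

\section{The rank of the period map}

Fix $F\in U$ and identify the tangent space of $U$ at $F$ with $J$. Write
$\Theta=T_Z(-\log B)$ for the sheaf of vector fields tangent to $B$, and let
$$
\kappa\colon J\to H^1(Z,\Theta)
$$
be the Kodaira--Spencer map of the family of pairs $(Z,B)$. We will first show
that the periods of $S$ detect the deformations of the pair, and then count those
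deformations. If $E_1,\ldots,E_{12}$ are the exceptional curves of $\sigma$, then
we have an exact sequence
\begin{equation}\label{blowup}
0\to T_Z\to\sigma^*T_{\PP^2}\to\bigoplus_{i=1}^{12}\OO_{E_i}(1)\to0.
\end{equation}

\begin{lemma}\label{vanishing}
We have $H^0(Z,T_Z)=0$ and $H^1(Z,T_Z(-B))=0$.
\end{lemma}

\begin{proof}
The zeros of a nonzero vector field on $\PP^2$ lie in the union of a line and a
point. A line contains at most three points of $\Xi$, which gives the first
statement.

We have $B=10H+2L$ and $B\cdot E_i=10$. So by (\ref{blowup}) it suffices to show
that $H^1(Z,\sigma^*T_{\PP^2}(-B))=0$. The isomorphism
$T_{\PP^2}\cong\Omega^1_{\PP^2}(3)$ and the Euler sequence give
$$
0\to\sigma^*T_{\PP^2}(-B)\to\OO(-10H)^{\oplus3}\to\OO(L-10H)\to0.
$$
The last term has no global sections. As $H$ is nef and big, the middle term has
no $H^1$ by the Kawamata--Viehweg theorem.
\end{proof}

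\begin{lemma}\label{torelli}
The kernel of the differential of the period map is contained in $\ker\kappa$.
\end{lemma}

\begin{proof}
The invariant part of $\pi_*T_S$ under the covering involution is $\Theta$, and
the Kodaira--Spencer map of the family of surfaces $S$ is $\kappa$ followed by the
inclusion $H^1(Z,\Theta)\subset H^1(S,T_S)$. The differential of the period map is
given by cup product with this class, see \cite{Vo}, I, Ch.~10. We have
$\Omega^1_S\cong T_S\otimes\pi^*P$. So if $\delta F$ is in the kernel, then
$\xi=\kappa(\delta F)$ satisfies $s\xi=0$ in $H^1(Z,\Theta(P))$ for all
$s\in H^0(Z,P)$.

Consider the exact sequence
$$
0\to T_Z(-B)\to\Theta\to T_B\to0.
$$
By Lemma \ref{vanishing} it is enough to show that the image $\xi_B$ of $\xi$ in
$H^1(B,T_B)$ is zero. Choose $s_1,s_2\in H^0(Z,P)$ without common zero on $B$.
They give a Koszul sequence
$$
0\to T_B\xrightarrow{(s_1,s_2)}T_B(P)^{\oplus2}\to T_B(2P)\to0.
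$$
The curve $B$ is ample, hence connected. We compute
\begin{align*}
\deg K_B&=(12H-3E)\cdot(12H-2E)=558,\\
2P\cdot B&=(12H-4E)\cdot(12H-2E)=552.
\end{align*}
So $T_B(2P)$ has negative degree, and $(s_1,s_2)$ is injective on $H^1(B,T_B)$.
From $s_1\xi_B=s_2\xi_B=0$ we get $\xi_B=0$.
\end{proof}

Let $J_0\subset J$ be the subspace of tangent vectors with $\delta G=0$. It has
dimension $70$. For $\delta F\in J_0$ we write $\delta M$ and
$\delta D=\tr(\adj(M)\,\delta M)$ for the corresponding variations of $M$ and $D$.

We will use a theorem of J\'ozefiak, see \cite{Jo}, Thm.~3.1. Let $M$ be a
symmetric $n\times n$ matrix over a polynomial ring over $\C$, and suppose that
the ideal $I$ of its minors of size $n-1$ has codimension $3$. Then the quotient
by $I$ has a free resolution of length $3$. Moreover, every symmetric matrix $M_1$
over this ring with $\tr(\adj(M)M_1)=0$ is of the form $A^tM+MA$ for a matrix $A$
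over the same ring.

\begin{lemma}\label{kernel}
The space of $\delta F\in J_0$ for which $\delta D$ lies in the ideal $(G,D)$ has
dimension at most $12$.
\end{lemma}

\begin{proof}
Let $I\subset\C[x_0,\ldots,x_3]$ be generated by the $5\times5$ minors of $M$,
which have degree $10$. By Lemma \ref{generic}(c) it has codimension $3$. By
J\'ozefiak's theorem the quotient ring has depth $1$, so $I$ is saturated.

Write $\delta D=cD+Gr$, with $c\in\C$ and $r$ of degree $8$. Both $D$ and
$\delta D$ lie in $I$, so $Gr\in I$. At the zeros of $I$ other than $p$, the form
$G$ does not vanish, so $r$ lies locally in $I$. At $p$, the form $x_1$ lies
locally in $I$. Hence $x_1r\in I$. As $x_1r$ has degree $9$, we find $r=0$.

Now $\tr\big(\adj(M)(\delta M-\frac c6M)\big)=0$. By J\'ozefiak's theorem and
homogeneity, there is a constant matrix $A$ with $\delta M=A^tM+MA$. Let $\Phi$ be
the symmetric $4$-linear form associated to $F$, and define a $4$-linear form on
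$\hL$ by
$$
\tau(u_1,u_2,u_3,u_4)=\Phi(Au_1,u_2,u_3,u_4).
$$
Since $\delta G=0$, the upper left block of $\delta M$ vanishes. This says that
$\tau$ is antisymmetric in $u_1,u_2$. It is also symmetric in $u_2,u_3$. The
transpositions $(12)$ and $(23)$ are conjugate in the group they generate, so
$\tau=0$.

Thus for every $u\in\hL$ the derivative of $F$ in the direction $Au$ vanishes on
$\hL$. By Lemma \ref{generic}(b) this implies $Au=0$. So $A$ lies in the
$12$-dimensional space $\mathrm{Hom}(V/\hL,V)$. It determines $\delta M$, and
hence $\delta F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rank}]
By Lemma \ref{torelli} it suffices to show that $\kappa$ has rank at least $70$.
As $H^0(Z,T_Z)=0$, there is an exact sequence
$$
0\to H^0(B,\OO_B(B))\to H^1(Z,\Theta)\to H^1(Z,T_Z).
$$
By (\ref{blowup}), the last group is the quotient of
$\bigoplus_{z\in\Xi}T_z\PP^2$ by the $8$-dimensional space
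$H^0(\PP^2,T_{\PP^2})$. A tangent vector $\delta F$ leaves the points of $\Xi$
fixed to first order if and only if $\delta g_3$ and $\delta g_4$ lie in the ideal
$(g_3,g_4)$. These pairs form a space of dimension $1+4$. So the image of $J$ in
$H^1(Z,T_Z)$ has dimension at least $25-5-8=12$.

On $J_0$ the surface $Z$ is constant, and $\kappa(\delta F)$ is the restriction of
$\delta D/e^2$ to $B$, viewed in $H^0(B,\OO_B(B))$. It vanishes only if
$\delta D/e^2$ is a constant multiple of $d$ on $Z$, that is, only if
$\delta D\in(G,D)$. By Lemma \ref{kernel} we get $\dim\kappa(J_0)\geq70-12=58$.
Hence the rank of $\kappa$ is at least $58+12=70$.
\end{proof}

\section{The monodromy group is large}

We will obtain enough monodromy by varying only the coefficient $Q_{22}$ in
(\ref{form}). Fix $F\in U$, and let $\cQ\cong\C^{10}$ be the space of quadratic
forms on $\hL$. If we replace $F$ by $F+\frac12Qy_2^2$ with $Q\in\cQ$, then $Z$
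does not change and $D$ becomes $D+QD'$. Let $B_Q\subset Z$ be the curve defined
by $(D+QD')/e^2$, and let $S_Q$ be the corresponding double cover. Let
$\cQ^\circ$ be the set of $Q$ for which $B_Q$ is smooth, and let $\Gamma_0$ be the
monodromy group of the family over $\cQ^\circ$, acting on $H^2(S,\Q)$. The
$Q$ with $F+\frac12Qy_2^2\in U$ form a nonempty Zariski open subset of
$\cQ^\circ$, so $\Gamma_0$ is contained in the monodromy group $\Gamma$ of the
family over $U$.

\begin{lemma}\label{reflections}
The group $\Gamma_0$ is either trivial or generated by the reflections in a single
$\Gamma_0$-orbit of classes of square $-2$.
\end{lemma}

\begin{proof}
The fundamental group of $\cQ^\circ$ is generated by meridians around the
components of codimension $1$ of $\cQ\setminus\cQ^\circ$, and meridians around the
same component are conjugate. We determine these components by locating the
singular points of $B_Q$.

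Since $D'$ vanishes to order at least $3$ at $p$, the scheme $B_Q\cap E$ does not
depend on $Q$. It consists of six reduced points, so $B_Q$ is smooth along $E$.

Let $Z^\circ$ be the open subset of $Z\setminus E$ where $D'\neq0$. The map
$Z^\circ\to\PP^{10}$ with coordinates $D/D'$ and the ten monomials $x_ix_j$ is a
locally closed embedding. The curves $B_Q\cap Z^\circ$ are its sections by the
hyperplanes in an affine chart of the dual space. So the closure $\Delta$ of the
set of $Q$ for which $B_Q\cap Z^\circ$ is singular is the part of the dual variety
in this chart. It is irreducible. By biduality it is not a hyperplane, and if it
is a hypersurface, then for general $Q\in\Delta$ the curve $B_Q\cap Z^\circ$ has
exactly one singular point, which is a node.

Finally, let $z\in Z\setminus E$ be a point with $D'(z)=0$ that lies on some
$B_Q$. Then $D(z)=0$. By Lemma \ref{generic}(e), we can choose a basis of $V'$ for
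which the upper left $4\times4$ block of $M'(z)$ is invertible. Near $z$, the
Schur complement of this block in the Hessian matrix of $F+\frac12Qy_2^2$ has the
form
$$
\begin{pmatrix}a&b\\b&c+Q\end{pmatrix},
$$
where $a,b,c$ do not depend on $Q$. From $D'(z)=D(z)=0$ we get $a(z)=b(z)=0$. The
maximal minors of $M''$ generate the ideal $(a,b)$. So by Lemma \ref{generic}(e)
there are only finitely many such points $z$, and $a,b$ are local coordinates at
each of them. Locally, $S_Q$ is isomorphic to
$$
w^2=a(c+Q)-b^2.
$$
It is singular above $z$ exactly when $Q$ lies in the affine hyperplane $\Delta_z$
given by $c(z)+Q(z)=0$. These hyperplanes are distinct, and none is contained in
$\Delta$.

For general $Q\in\Delta_z$, the only singular point of $S_Q$ is therefore the one
above $z$. If $\alpha a+\gamma b$ is the linear part of $c+Q$ at $z$, then
$4\alpha+\gamma^2\neq0$, so this point is an ordinary double point. Take
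$Q_1\in\cQ$ with $Q_1(z)=1$. The critical value near $z$ of the function
$a(c+Q+sQ_1)-b^2$ is $-s^2/(4\alpha+\gamma^2)+O(s^3)$. By the Picard--Lefschetz
formula, a meridian around $\Delta_z$ acts as the square of a reflection, hence
trivially.

If $\Delta$ is a hypersurface, then for general $Q\in\Delta$ the surface $S_Q$ has
a single ordinary double point. A meridian around $\Delta$ then acts as a power of
the reflection in the vanishing cycle, which has square $-2$. The lemma follows.
\end{proof}

\begin{lemma}\label{fixed}
Every $\Gamma_0$-invariant class in $H^2(S,\Q)$ is of type $(1,1)$.
\end{lemma}

\begin{proof}
The total space of the family over $\cQ^\circ$ is given birationally by the
equation $w^2=D+QD'$, which can be solved for one of the coefficients of $Q$. So
it is birational to $Z\times\C^{10}$, and a smooth projective compactification of
it has $h^{2,0}=0$. Every invariant class is the restriction of a class on this
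compactification, see \cite{De1}, Thm.~4.1.1.
\end{proof}

We will also need a lemma of Deligne, see \cite{De2}, \S4.4. Consider a complex
vector space with a nondegenerate symmetric form. Suppose that a group is
generated by the reflections in the vectors of one of its orbits, and that this
orbit spans the space. Then the group is either finite or Zariski dense in the
orthogonal group.

\begin{proof}[Proof of Proposition \ref{monodromy}]
Let $\mathrm{Inv}\subset H^2(S,\Q)$ be the space of $\Gamma_0$-invariants. By
Lemma \ref{fixed} it is contained in $\NS(S)_\Q$. Since $p_g(S)>0$, the group
$\Gamma_0$ is not trivial. Let $\mathrm{Van}$ be the span of the orbit in Lemma
\ref{reflections}, so that $\mathrm{Inv}=\mathrm{Van}^\perp$. The space
$\mathrm{Inv}$ contains an ample class, so it is nondegenerate by the Hodge index
theorem. Hence
$$
H^2(S,\Q)=\mathrm{Inv}\oplus\mathrm{Van},\qquad H^{2,0}(S)\subset\mathrm{Van}_\C.
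$$
A nonzero $\Gamma_0$-stable subspace of $\mathrm{Van}_\C$ is not orthogonal to the
whole orbit. It therefore contains one vector of the orbit, and then all of them.
So $\mathrm{Van}$ is absolutely irreducible.

If $\Gamma_0$ were finite, it would preserve a definite form on $\mathrm{Van}_\R$,
and by Schur's lemma the intersection form would be definite there. This is not
the case, as $\mathrm{Van}_\R$ contains classes of square $-2$ as well as the real
parts of the holomorphic $2$-forms. By Deligne's lemma, $\Gamma_0$ is Zariski
dense in the orthogonal group of $\mathrm{Van}$.

Now let $F$ be very general. Then every class in $\NS(S)$ stays of type $(1,1)$
under parallel transport in $U$, so $\NS(S)_\Q$ and $T$ are stable under $\Gamma$.
The intersection $\NS(S)_\Q\cap\mathrm{Van}$ is a proper $\Gamma_0$-stable
subspace of $\mathrm{Van}$, so it is zero. We conclude that
$\NS(S)_\Q=\mathrm{Inv}$ and $T_\Q=\mathrm{Van}$.
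\end{proof}

\section{Examples without primitive Hodge classes}

The Hodge classes used in Section 3 live on the auxiliary surface $S$. By using
the freedom to add any element of $R$ to the equation, we can arrange that the
fourfold itself has none beyond the obvious ones. Such a fourfold contains no
plane, for instance.

\begin{proposition}
The smooth unirational quartic fourfolds $X$ for which every Hodge class in
$H^4(X,\Q)$ is a multiple of the square of the hyperplane class are dense among
all smooth quartic fourfolds.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the set of smooth forms in $J\oplus R$. The monodromy group of
the family of all smooth quartic fourfolds is Zariski dense in the orthogonal
group of the primitive cohomology, see \cite{Bea}. By Lemma \ref{monoid}, the
variety $\mathrm{GL}_6\times\mathcal A$ dominates the base of that family. So the
monodromy group over $\mathcal A$ has finite index in the full one, and its
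Zariski closure contains the special orthogonal group.

Over a nonempty Zariski open subset $U'\subset U$, the projection
$\mathcal A\to J$ is a topological fiber bundle with connected fibers. The
monodromy group of a fiber is then normal in that of $\mathcal A$. Hence it is
either finite, or its Zariski closure contains the special orthogonal group.

If it is finite, then the Hodge structure is locally constant on the fiber, by the
theorem of the fixed part. By the infinitesimal Torelli theorem for hypersurfaces,
see \cite{Vo}, II, Ch.~6, the space $R$ then lies in the Jacobian ideal of every
form in the fiber. However, $y_1^2y_2^2\in R$ is not in the Jacobian ideal of
$$
x_0^3y_1+y_1^4+y_2^4+x_1^4+x_2^4+x_3^4\in\mathcal A,
$$
and this is a Zariski open condition on smooth forms. After shrinking $U'$ we may
therefore assume that no fiber has finite monodromy.

For a very general member of a fiber, the primitive Hodge classes form a subspace
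that is stable under the monodromy of the fiber. It is a proper subspace because
$h^{3,1}\neq0$, so it is zero. The set $\Sigma\cap U'$ is dense in $J$, and the
very general members are dense in each fiber. The result now follows from Theorem
\ref{precise} and Lemma \ref{monoid}.
\end{proof}

\end{document}
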